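\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Lagrangian immersions with a single double point, via conics]
{Exact Lagrangian immersions with a single double point: a proof via conics}
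\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Ekholm and Smith that, in even
dimensions above four, a closed orientable manifold with $\chi\neq-2$ which
has an exact Lagrangian immersion in Euclidean space with a single transverse
double point is the standard sphere. Smooth and broken holomorphic disks on the
Lagrange surgery of Maslov number two are written as the solutions of one
Riemann--Hilbert problem on a fixed Hilbert space, so their moduli space is
charted and framed without gluing. The argument also avoids an obstruction to
framing the fillings used in the earlier proofs.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main result}
An immersion $\iota$ of an $n$-manifold in $\C^n$ is \emph{exact Lagrangian}
if $\iota^*\sum y_j\,dx_j$ is exact. We prove the following statement, which
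is \cite[Theorem 1.1]{ES1}.

\begin{Theorem}\label{Thm:Main}
Let $n=2k$ with $k>2$, and let $K$ be a closed orientable $n$-manifold with
$\chi(K)\ne-2$. Suppose there is an exact Lagrangian immersion
$\iota\colon K\to\C^n$ whose only self-intersection is one transverse double
point. Then $K$ is diffeomorphic to $S^n$.
\end{Theorem}

\begin{Example}\label{Ex:Whitney}
If $\Gamma\subset\C$ is an embedded closed curve containing a real segment
through $0$, then $\{\zeta v:\zeta^2\in\Gamma,\ v\in S^{n-1}\subset\R^n\}$ is
such an immersion of $S^n$, the \emph{Whitney sphere}.
\end{Example}

\subsection{Context}
By Gromov's theorem \cite{Gr} at least one double point is necessary, and by
\cite{EEMS} the condition on $\chi(K)$ cannot be removed. The difficult part of
Theorem \ref{Thm:Main} is to exclude exotic spheres. Ekholm and Smith
\cite{ES1}, following Abouzaid \cite{Ab}, approach it by filling a Lagrange
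surgery of $K$ with a space of perturbed holomorphic disks. This requires a
$C^1$ gluing theorem, a cap for the broken disks, and coherent trivializations
of index bundles. Their sequel \cite{ES2}, the simplest treatment known to us,
carries out the same plan on the immersion itself.

For a Lagrangian homotopy sphere in $T^*S^n$, generating functions
\cite{AG2,AACK} and Floer homotopy theory \cite{PS} show that its class in the
cokernel of $J$ is a multiple of the Hopf element $\eta$. A conclusion of that
kind leaves $2$-torsion undecided, already for $n=10$.

\subsection{About the proof of Theorem \ref{Thm:Main}}
The double point has two Lagrange surgeries. In \cite{ES1} the one of Maslov
number $n$ is used. We use the other one, $L$, on which a generator $\beta$ of
$H_1(L)$ has Maslov index $2$. The boundaries of the holomorphic disks of class
$\beta$ sweep out $L$ with degree $\pm1$. The disks of class $2\beta$ form an
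$(n+1)$-dimensional space, bounded by the unordered pairs of disks of class
$\beta$ that meet. This relation is the first case of Fukaya's Maurer--Cartan
equation \cite{Fu}. We show that in framed bordism it says
\[
\Sym[K]=0\in\pi_n^s,
\]
where $\Sym$ is the symmetric square operation.

The simplification comes from taking the domains to be the conics
$w^2=(z-b)(1-\bar bz)$, $|z|\le1$, which break exactly when $|b|=1$. A map from
any of them has the form $f(z)+wg(z)$, and the boundary condition on $(f,g)$ is
smooth in $b$ on the closed disk. Whitney's lemma on even functions thus
replaces the gluing theorem. A single homotopy of matrices frames the space
together with its boundary, and no cap is needed.

A count of fixed points in Burnside rings shows that $\Sym$ detects every
exotic sphere except possibly one, which exists for $n\equiv2\bmod8$ and has
non-zero $\alpha$-invariant. We exclude it by linear algebra on Floer
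complexes. These last two steps quote general theorems: the splitting of the
image of $J$, the Segal conjecture, and the $h$-principle for caustics. They
are stated where they are used. Gluing enters only through the usual
description of the ends of one-dimensional moduli spaces.

Several ideas are borrowed. Lemma \ref{Lem:Homology} and the use of surgery
follow \cite{ES1}. Lemma \ref{Lem:Degree} uses Gromov's inhomogeneous equation
and the dimension count of \cite{ES2}, and Lemma \ref{Lem:Sphere} uses a
centralizer argument as in \cite{Fu,Da}. Equivariant finite-dimensional
reduction is as in \cite{BF}, and normalization by barycenters goes back to
Hersch \cite{He}. For closed curves and integrable $J$, holomorphic charts at a
node replace gluing in \cite{RRS}. The squaring operations are those of
\cite{Se,Cr}; for operations studied through Burnside rings see also
\cite{Gu}. Triangular changes of basis in families of Morse complexes appear in
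\cite{Ba,Ig}.

\subsection{The earlier fillings}
We change the cobordism, rather than shorten its construction, because the
filling in \cite{ES1} cannot be framed. Here is the reason; nothing below
depends on it.

In the notation of \cite[Section 3]{ES1} the filling is
$\mathcal B=\overline{\cF}(0\beta)\cup(\mathcal D\times_L\cM^*(\beta))$, and
$\pa\mathcal B$ consists of the constant disks. The $3$-manifold $\mathcal D$
maps to $L$, and its image contains the boundary of the perturbed component of
every broken disk. Take a generic $q\in L$ outside this image. Consider the
pairs formed by a point of $\mathcal B$ and a boundary point of its disk which
maps to $q$; on the cap, the disk is the element of $\cM^*(\beta)$. These
boundary points avoid the nodes. So the pairs form a compact surface, cut out
by $n$ equations from a family of oriented $1$-manifolds over $\mathcal B$. Its
boundary is one circle, coming from the constant disk at $q$. A stable framing
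of $\mathcal B$ would frame the surface and give this circle its rotation
invariant framing. But that framed circle represents $\eta\ne0$. The same test
applies to any cap for the boundary $\cF_1\times\cM$ in \cite{ES2} obtained by
filling the first factor.

\subsection{Organization of the paper}
Section \ref{Sec:Top} constructs $L$ and determines the homotopy type of $K$.
Section \ref{Sec:Cob} proves that $\Sym[K]=0$ and deduces Theorem
\ref{Thm:Main} from two propositions, which are proved in Sections
\ref{Sec:Sym} and \ref{Sec:Alpha}.

\section{Topological restrictions from holomorphic disks}\label{Sec:Top}

Let $\iota\colon K\to\C^n$ be as in Theorem \ref{Thm:Main}. Then $K$ is
connected, since otherwise some component would be embedded. After a small
exact deformation and a rescaling, the Legendrian lift of $\iota$ is embedded
and its only Reeb chord $a$ has length $1$. After a symplectomorphism,
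$\iota(K)$ agrees with $\R^n\cup i\R^n$ near the double point. We write $D$ for
the closed unit disk, and ``area'' means symplectic area.

\subsection{Legendrian homology}
We use three known facts. First, $\chi(K)=2(-1)^{|a|}$, where $|a|$ is the
grading of $a$ \cite[Section 3]{EES2}. Second, suppose that the Legendrian
algebra has an augmentation over a field $\mathbb F$, where $\mathbb F=\Z/2$ or
$K$ is spin. Then the number of chords is at least
$\frac12\dim H_*(K;\mathbb F)$; see \cite{EES3} and \cite[Theorem 1.2]{EESa}.
Third, if in addition the Maslov class vanishes, then the linearized homology
is non-zero in degree $n$ \cite[Theorem 5.5]{EESa}.

\begin{Lemma}\label{Lem:Homology}
$K$ is an integral homology sphere, and $|a|=n$.
\end{Lemma}

\begin{proof}
As $\chi(K)\ne-2$, the algebra lies in even degrees. Its differential is
therefore zero, and it has an augmentation. So $K$ is a mod $2$ homology
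sphere, hence spin, hence a homology sphere over every field. In particular
the Maslov class vanishes, and the third fact gives $|a|=n$.
\end{proof}

\subsection{Lagrange surgery}
Let $\zeta(t)$ be an embedded curve in one of the two punctured quadrants
$\{x\ge0,\ \pm y\ge0\}\setminus\{0\}$ which follows the two bounding rays
outside a compact set. Lagrange surgery \cite{Po} replaces a neighborhood of
the double point by the handle $\{\epsilon\,\zeta(t)v:v\in S^{n-1}\}$. The
result is an embedded Lagrangian $L_\epsilon$, and $H_1(L_\epsilon)$ is
generated by a class $\beta$ whose area tends to $1$ as $\epsilon\to0$.

The Maslov index of $\beta$ depends only on $|a|$ and on the local model, so it
can be read off from Example \ref{Ex:Whitney}. There the two surgeries push
$\Gamma$ to either side of $0$. If the new curve does not enclose $0$, a branch
of $\sqrt\Gamma\cdot v$ bounds a disk in $\C v$ of Maslov index $2$. We take
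this surgery. Then $L_\epsilon$ is monotone and orientable, and is
diffeomorphic to the spin manifold $K\#(S^1\times S^{n-1})$.

Holomorphic disks of class $\beta$ have least area, so they do not bubble and
are simple \cite{La}. For a generic tame $J$, standard at infinity, such disks
with one boundary marked point form a closed oriented $n$-manifold $\cM^*$. Let
$m$ be the degree of the evaluation map $\cM^*\to L_\epsilon$. It is
independent of $J$.

\begin{Lemma}\label{Lem:Degree}
For small $\epsilon$ we have $m=\pm1$.
\end{Lemma}

\begin{proof}
Take a generic path of smooth maps $\sigma_r\colon D\to\C^n$, $0\le r\le1$,
supported in $|z|<\frac12$, with $\sigma_0=0$ and $|\int\sigma_1|$ large.
Consider
\begin{equation}\label{Eq:Gromov}
\pa u/\pa\bar z=\sigma_r .
\end{equation}
By Stokes' theorem, no solution with $r=1$ has boundary on any $L_\epsilon$.
The energy of a solution is bounded in terms of its area.

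The solutions with boundary on $\iota(K)$ having $p$ positive and $q$ negative
corners have area $p-q$. They form a manifold of dimension $n+1+2p-nq$, by the
index formula \cite{EES1} with $|a|=n$. This dimension is negative when
$q\ge p+2$. So all these solutions have area at least $-1$.

We claim that for small $\epsilon$ there is no solution on $L_\epsilon$ of
class $j\beta$ with $j\le-2$. Suppose that $u_i$ are such solutions, with
$\epsilon_i\to0$. Their energies are bounded. After passing to a subsequence,
all but finitely many boundary points have a half-disk neighborhood on which
the $u_i$ have area less than $\frac12$. Nearby points of $L_\epsilon$ are
joined in $L_\epsilon$ by paths of length at most a constant times their
distance, uniformly in $\epsilon$. Hence the area of a half-disk whose free arc
has image of length $l$ is within $Cl^2$ of a multiple of the area of $\beta$.
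On the half-disks above it is therefore at most $Cl^2$, and Morrey's lemma
gives uniform H\"older bounds.

We obtain a limit $u$ with boundary on $\iota(K)$. It is also continuous at the
exceptional points, by finiteness of energy and the monotonicity lemma, applied
away from the double point. Its area is at most $-2$ by Fatou's lemma. Near a
boundary point which maps to the double point, $\sum u_j^2$ equals $\pm|u|^2$
on $\pa D$. It extends holomorphically by reflection, so its zeros are
isolated. Thus $u$ has finitely many corners, which contradicts the bound $-1$
and proves the claim.

Fix such an $\epsilon$ and perturb $J$ and $\sigma$ slightly to achieve
transversality. By Gromov compactness the non-existence statements persist in
the classes $j\beta$, $j\le0$. So the solutions of class $-\beta$ form a closed
oriented $(n-1)$-manifold, which defines a cycle $P$ in $L_\epsilon$ by
evaluation at $1$. For a generic point $x\notin P$, consider the $1$-manifold
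of solutions of class $0$ with $u(1)=x$. It has one boundary point, the
constant map. At each of its ends a single disk of class $\beta$ through $x$
bubbles off at $1$. The ends thus correspond to the intersections of $P$ with
the boundaries of the disks of class $\beta$ through $x$. These boundaries
represent $m\beta$, so $m\,(P\cdot\beta)=\pm1$.
\end{proof}

From now on $L=L_\epsilon$ for such an $\epsilon$, rescaled so that $\beta$ has
area $1$.

\subsection{Homotopy type}

\begin{Lemma}\label{Lem:Sphere}
$K$ is a homotopy sphere, and so $\pi_1L=\Z$.
\end{Lemma}

\begin{proof}
Some component of $\cM^*$ maps to $L$ with non-zero degree, so the image of its
fundamental group has finite index in $\pi_1L=\pi_1K*\Z$. The component is an
oriented circle bundle, so this image centralizes an element of homology class
$\beta$. Such an element is not conjugate into $\pi_1K$, and its centralizer in
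the free product is cyclic. Hence $\pi_1K*\Z$ is virtually cyclic, which forces
$\pi_1K=1$.
\end{proof}

By \cite{KM}, $K$ has stable framings, and their classes $[K]\in\pi^s_n$ form a
coset of the image of $J$.

\begin{Lemma}\label{Lem:Frame}
For each stable framing of $K$ there is a frame $B\colon L\to GL_n(\C)$, with
$B(p)\R^n=T_pL$, which has the following properties.
\begin{enumerate}
\item $B$ is homotopic to $\diag(\lambda,1,\dots,1)$, where
$\lambda\colon L\to S^1$ has degree one on $\beta$.
\item With this framing, or with its twist by any map
$L\xrightarrow{\lambda}S^1\to O$, we have $[L]=\pm[K]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Extend the stable framing over the trace of the surgery. The resulting
trivialization of $TL\oplus\R$ has a Gauss map $L\to S^n$ of degree
$\chi(L)/2=0$, so it comes from a frame $B$. Put $\lambda=\det B/|\det B|$,
which has degree one because $\beta$ has Maslov index $2$. The remaining
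obstructions to (1) lie in $H^{n-1}(L;\pi_{n-1}U)$ and in $H^n(L;\pi_nU)=0$.
The first vanishes because, stably, $B$ extends over the disk in $K$ bounded by
an end of the handle. For (2), note that $\lambda$ extends over the trace.
\end{proof}

\section{Cobordisms from Riemann--Hilbert problems}\label{Sec:Cob}

\subsection{Squaring operations and charts}
We recall some standard notions \cite{Se,Cr}. A finite covering of $X$ defines
a class in stable cohomotopy $\pi^0(X)$. By the Barratt--Priddy--Quillen
theorem, every class becomes a difference of coverings after pull-back by an
acyclic map. Identities between operations can therefore be checked on such
differences. Let $G=\Z/2$ act trivially on $X$. The equivariant theory
$\pi^*_G(X)$ is associated in the same way with finite $G$-sets. Taking
underlying sets, fixed sets and orbit sets gives three stable operations
$\pi_G^*\to\pi^*$. We denote the last two by $x^G$ and $x/G$.

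Let $\tau$ be a double cover of $X$. The smash product of two copies of
$\xi\in\pi^0(X)$, indexed by the sheets of $\tau$ and exchanged by $G$, is a
class $N_\tau(\xi)\in\pi^0_G(X)$. It satisfies $N_\tau(\xi)^G=\xi$ and
$N_\tau(\xi+\xi')=N_\tau(\xi)+N_\tau(\xi')+[\tau]\xi\xi'$. For a covering $Y$
it is $\tau\times_G(Y\times_XY)$, whose orbit space is the fiberwise symmetric
square of $Y$. Hence $\Sym\xi=N_\tau(\xi)/G$ is independent of $\tau$, and
\begin{equation}\label{Eq:Add}
\Sym(\xi+\xi')=\Sym\xi+\Sym\xi'+\xi\xi'.
\end{equation}
In particular $\Sym$ is an endomorphism of $\pi_n^s=\tilde\pi^0(S^n)$.

\begin{Theorem}\label{Thm:Sym}
For every stable framing of $K$ we have $\Sym[K]=0$.
\end{Theorem}

We represent classes by charts, which makes equivariant transversality
unnecessary. A \emph{chart} $(T,V,s)$ of dimension $j$ consists of a
$G$-manifold $T$, a representation $V$, a continuous equivariant map
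$s\colon T\to V$ with compact zero set, and a \emph{framing}, that is, an
equivariant stable isomorphism $TT\cong V\oplus\R^j$ near that set. The
Pontryagin--Thom collapse followed by $s$ gives a class in $\pi_j^G$. The
boundary of a chart has class zero. The underlying class is that of the framed
zero set of a generic perturbation of $s$.

Similarly, a fiberwise chart of dimension $0$ over $L$ gives a class in
$\pi^0_G(L)$. Its total space represents the integral $\int_L$ of this class
over the framed manifold $L$. The fiberwise square of a chart, with factors
indexed by $\tau$, represents $N_\tau$ of its class.

\subsection{Smooth and broken disks}
By a compactly supported $C^1$-small diffeomorphism we make $L$ real analytic.
We transport $B$, $\lambda$ and the symplectic form $\omega$ along with it, and
$\omega$ still tames the standard complex structure. In this section only that
complex structure is used. Define $R(p+iB(p)y)=y$ for $p\in L$ and small
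$y\in\R^n$, and extend $R$ smoothly to $\C^n$. Near $L$ the equation of $L$ is
$R=0$, and $dR_p(v)=\im(B(p)^{-1}v)$.

For $b\in D$ let
\[
C_b=\{(z,w)\in D\times\C:\ w^2=(z-b)(1-\bar bz)\},
\]
with $G$ acting by $w\mapsto-w$. If $|b|<1$, then $C_b$ is a disk. If $|b|=1$,
it consists of the two disks $w=\pm c(z-b)$, where $c^2=-\bar b$, joined at the
boundary point $z=b$. On $\pa C_b$, where $|z|=1$, we have
\begin{equation}\label{Eq:w}
w^2=z\,|z-b|^2,\qquad \bar w=w/z .
\end{equation}

Let $\cA$ be the Hilbert space of expressions $u=f+wg$ with
$f,g\in H^1(S^1;\C)$. For each $b$ it is an algebra of functions on $\pa C_b$.
The product depends on $b$, but complex conjugation does not. Let
$\cY\subset\cA^n$ consist of the real elements, and $\cX\subset\cA^n$ of those
for which $f$ and $g$ extend holomorphically over $D$. The smooth elements of
$\cX$ are the holomorphic maps $C_b\to\C^n$ which are smooth up to the
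boundary. For $|b|=1$ these are the pairs of disks $u_\pm=f\pm c(z-b)g$ that
agree at $b$.

\begin{Lemma}\label{Lem:Smooth}
For a smooth function $\Phi$ on $\C^n$, composition on $\pa C_b$ defines a
smooth map $D\times\cA^n\to\cA$, $(b,u)\mapsto\Phi(u)$.
\end{Lemma}

\begin{proof}
The functions
\[
\tfrac12\bigl(\Phi(x+\rho y)+\Phi(x-\rho y)\bigr),\qquad
\tfrac1{2\rho}\bigl(\Phi(x+\rho y)-\Phi(x-\rho y)\bigr)
\]
are smooth and even in $\rho\in\R$. By Whitney's lemma \cite{Wh} they are
smooth functions $\Phi_0,\Phi_1$ of $(x,y,\rho^2)$, respectively even and odd
in $y$. By \eqref{Eq:w}, $\Phi(u)=\Phi_0+wz^{-1/2}\Phi_1$, evaluated at
$(f,z^{1/2}g,|z-b|^2)$. The choice of $z^{1/2}$ does not matter. Both
coefficients are smooth functions of $(b,z,f(z),g(z))$, and such functions act
smoothly on $H^1(S^1)$.
\end{proof}

We fix parametrizations as follows. Let $u\colon(C_b,\pa C_b)\to(\C^n,L)$ be
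holomorphic of total class $2\beta$. Call it \emph{balanced} if its area
measure has barycenter $0\in\C^2$:
\begin{equation}\label{Eq:Bal}
\int_{C_b}z\,u^*\omega=0,\qquad\int_{C_b}w\,u^*\omega=0 .
\end{equation}
If $|b|=1$, both components then have class $\beta$, because neither of the
lines $w=\pm c(z-b)$ contains the origin. So in all cases
$\lambda(u)=ze^{ih}$ on $\pa C_b$ for a real $h=h_0+wh_1\in\cA$, unique modulo
$2\pi$. Let $\hat h(b)$ be the value at $b$ of the harmonic extension of $h_0$.
Let $Z\subset D\times\cX$ be the set of balanced $(b,u)$ for which $h$ can be
chosen with $\hat h(b)=0$. We use this choice of $h$ on and near $Z$.

\begin{Lemma}\label{Lem:Compact}
$Z$ is compact.
\end{Lemma}

\begin{proof}
Take $(b_i,u_i)\in Z$ with $b_i\to b$. Apply Gromov compactness to the maps
$(z,u_i)$, which have boundary on $S^1\times L$. Suppose the limit has a
component on which $z$ is a constant $z_0\in S^1$ and $u$ is not constant. Then
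$w$ is also constant there. This component carries at least half of the area.
By the first equation in \eqref{Eq:Bal} it carries exactly half, and the other
half lies on a similar component over $-z_0$. By the second equation the two
values of $w$ are opposite. Then \eqref{Eq:w} gives
$|z_0-b|^2=-|z_0+b|^2$, which is impossible.

The limit is therefore a balanced map $u\colon C_b\to\C^n$, and the convergence
is uniform, and smooth away from $z=b$. So the coefficients
\[
f_i=\frac{u_i(z,w)+u_i(z,-w)}2,\qquad g_i=\frac{u_i(z,w)-u_i(z,-w)}{2w}
\]
converge smoothly away from $b$. If $|b|<1$, the maximum principle gives
convergence near $b$ too. If $|b|=1$, extend $u_i$ by Schwarz reflection in the
real analytic $L$, using the involution
$(z,w)\mapsto(1/\bar z,\bar w/\bar z)$ of the conic. This extends $f_i$ and
$g_i$ holomorphically to a fixed disk around $b$, and the maximum principle
applies again.
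\end{proof}

\subsection{The index bundle}
By Lemma \ref{Lem:Smooth}, $(b,u)\mapsto R(u)$ is a smooth equivariant map
$D\times\cX\to\cY$. At a point of $Z$ its derivative in $u$ is $D_{B(u)}$,
where
\[
D_Mv=\im(M^{-1}v),\qquad M\in GL_n(\cA).
\]
In terms of $(f,g)$, multiplication by $M$ is an invertible $2n\times2n$ matrix
function on $S^1$. So $D_M$ is a linear Riemann--Hilbert operator, and is
Fredholm. Follow the homotopy of Lemma \ref{Lem:Frame}(1) and then shrink $h$
linearly to zero. This gives a path $M_t$, continuous in $(b,u)\in Z$, from
$M_0=B(u)$ to $M_1=\diag(z,1,\dots,1)$.

The operator $D_{M_1}$ does not depend on $(b,u)$. Fourier expansion shows that
it is onto. Its kernel consists of the $v$ with
\[
v_1=c_0+tz+\bar c_0z^2+w(c_1+\bar c_1z),\qquad
c_0,c_1\in\C,\quad t\in\R,\quad v_2,\dots,v_n\in\R .
\]
As a representation this is $\R^{n+2}\oplus\C_-$, where $G$ acts on $\C_-$ by
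$-1$.

Let $W\subset\cY$ consist of the elements $f+wg$ in which $f$ involves only the
powers $z^{-d},\dots,z^d$, and $g$ only $z^{-d},\dots,z^{d-1}$. By Lemma
\ref{Lem:Compact}, for large $d$ all the $D_{M_t}$ are onto modulo $W$. Then
\[
T=\{(b,u)\text{ near }Z:\ R(u)\in W\}
\]
is a finite-dimensional $G$-manifold with boundary $\{|b|=1\}$. It consists of
smooth maps, by elliptic regularity. The set $Z$ is the zero set of
\[
s=\Bigl(R(u),\ \int z\,u^*\omega,\ \int w\,u^*\omega,\ \hat h(b)\Bigr)\colon
T\longrightarrow V=W\oplus\C\oplus\C_-\oplus\R .
\]
The spaces $\cK_t=D_{M_t}^{-1}(W)$ form a vector bundle over $Z\times[0,1]$.
Hence along $Z$
\[
TT\cong\C\oplus\cK_0\cong\C\oplus\cK_1
\cong\C\oplus W\oplus\R^{n+2}\oplus\C_-\cong V\oplus\R^{n+1},
\]
and $(T,V,s)$ is a chart with boundary, of dimension $n+1$.

\subsection{The boundary}
We make the same construction for single disks. For $p\in L$ put
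$b=\lambda(p)$. Let $W_p$ be the space of $\R^n$-valued trigonometric
polynomials of degree at most $d$ which vanish at $b$. Let $T'_p$ consist of
the holomorphic maps $u\colon D\to\C^n$ with $u(b)=p$ and
$R(u|_{\pa D})\in W_p$ which are near a disk of class $\beta$ on $L$ with
$\int z\,u^*\omega=0$. Put
\[
s'(u)=\Bigl(R(u),\int z\,u^*\omega\Bigr)\in V'_p=W_p\oplus\C .
\]
The last equation fixes the parametrization of a disk transversally, up to
rotation. Indeed, it says that $0$ is the minimum of
$x\mapsto\int\log\bigl(|1-\bar xz|^2/(1-|x|^2)\bigr)u^*\omega$, which is proper
and has positive hyperbolic Hessian. So the zero set of $s'$ is the compact
moduli space of disks of class $\beta$ with one boundary marked point.

Define $M_t$ as before, with $h(b)=0$. Take $d$ so large that the $D_{M_t}$,
acting between functions that vanish at $b$, are onto modulo $W_p$. Let
$\cK'_t(u)$ be the preimage of $W_p$ among these functions. Then $\cK'_0$ is
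the tangent space of $T'_p$. The bundle $\cK'_1$ depends only on $b$, and
rotation identifies it with $V'$. This makes $T'\to L$ a fiberwise chart, with
a class $\xi\in\pi^0(L)$.

The degree of $\xi$ is the Fredholm degree of the problem of finding disks of
class $\beta$ through $p$. It is unchanged when $J$ is made generic, so it is
$\pm1$ by Lemma \ref{Lem:Degree}. (The space of maps of class $\beta$ through
$p$ is connected, so orientations are unique up to an overall sign.) Let
$\gamma\subset L$ be an embedded circle representing $\beta$. Every class of
degree $\pm1$ in $\pi^0(S^1)=\Z\oplus\Z/2$ is the $J$-image of a loop in $O$.
After twisting the framing of $T'$ by such a loop in the variable $b$, we may
assume
\begin{equation}\label{Eq:Norm}
\xi|_\gamma=1 .
\end{equation}
Let $\tau$ be the double cover $c^2=-\bar\lambda$ of $L$.

\begin{Lemma}\label{Lem:Boundary}
The chart $\pa T$ represents $\int_L\lambda^*\kappa\cdot N_\tau(\xi)$, where
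$\kappa\in\pi^0_G(S^1)$ is the $J$-image of an automorphism of a $G$-vector
bundle over $S^1$.
\end{Lemma}

\begin{proof}
For $|b|=1$, restriction to the two components identifies $W$ with the pairs of
trigonometric polynomials of degree at most $d$ that agree at $b$. Among the
equations $s=0$, impose first $R(u(b))=0$ and $h(b)=0$. They say that $p=u(b)$
lies in $L$ and that $b=\lambda(p)$. They are transverse, because our choice of
$d$ allows $b$ and $u(b)$ to vary independently in $\pa T$.

What remains is the space of pairs $u_\pm\in T'_p$, indexed by the two values
of $c$. Put $\mu_\pm=\int z\,u_\pm^*\omega$ and $a_\pm=\int u_\pm^*\omega$. The
integrals in \eqref{Eq:Bal} are $\mu_++\mu_-$ and
$c(\mu_+-\mu_-)-cb(a_+-a_-)$. The term $a_+-a_-$ vanishes when $R(u)=0$, so a
linear homotopy removes it without changing the zero set. We are left with the
fiberwise square of $(T',V',s')$.

To compare framings, use for each $t$ the exact sequence
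\[
0\longrightarrow\cK'_t(u_+)\oplus\cK'_t(u_-)\longrightarrow\cK_t
\xrightarrow{\ v\mapsto M_t(b)^{-1}v(b)\ }\C^n\longrightarrow0 .
\]
At $t=0$ the imaginary part of the last map is the differential of the equation
$R(u(b))=0$, and its real part is $dp$ in the frame $B$. The direction of $b$
cancels the equation $h(b)=0$. So the framing from $T$, and the framing from
$B$ and the two copies of $T'$, are transported along the same homotopy. They
can differ only in the identifications made at $t=1$, and these depend only on
$b$.
\end{proof}

Stably, $\kappa$ is given by two loops $\kappa_+$ and $\kappa_-$ in $O$, which
act on the trivial and on the sign representations respectively.

\begin{Lemma}\label{Lem:Kappa}
The loop $\kappa_-$ is homotopic to a constant.
\end{Lemma}

\begin{proof}
Frame the normal bundle of $\gamma$. For a map $\phi$ from a closed stably
framed $n$-manifold to $L$, let $\langle\phi\rangle\in\pi_1^s=\Z/2$ be the
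class of $\phi^{-1}(\gamma)$. Maps into a neighborhood of $L$ are retracted to
$L$. Let $Y$ be the perturbed zero set of either the underlying chart or the
fixed chart of $\pa T$, and let $\nu\colon Y\to L$ be evaluation at the node.
By \eqref{Eq:Norm} and the proof of Lemma \ref{Lem:Boundary},
$\langle\nu\rangle$ is the class of $\gamma$, twisted by $\kappa_+\kappa_-$ in
the first case and by $\kappa_+$ in the second. It suffices to show that these
two values agree.

For $(b,u)\in T$ put $\phi_t=u(e^{it},e^{it/2}|e^{it}-b|)$. The map $\phi_0$ is
defined on all of $T$, so $\langle\phi_0|_Y\rangle=0$. Cut $Y$ along
$Y_1=\{b=1\}$ and write $b=e^{i\vartheta}$ with $0\le\vartheta\le2\pi$. Then
$\phi_{t\vartheta}$, $0\le t\le1$, is a homotopy from $\phi_0$ to $\nu$. It is
constant at $\vartheta=0$, and at $\vartheta=2\pi$ it runs around the boundary
of one component, say $u_+$. Therefore
\[
\langle\nu\rangle=\langle Y_1\times S^1\to L,\ (u,z)\mapsto u_+(z)\rangle ,
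\]
where $S^1$ has the bounding framing.

Let $X\to L$ be a perturbed zero set of $s'$, and $X_1$ its part over
$\lambda^{-1}(1)$. In the fixed case $Y_1=X_1$; let $\Gamma\subset
X_1\times S^1$ be the preimage of $\gamma$. In the underlying case we may take
$Y_1=X_1\times_LX$, with independent perturbations of the factors. The preimage
of $\gamma$ is then $\Gamma\times_LX$, where $\Gamma$ maps to $L$ by the node.
This map lands in $\lambda^{-1}(1)$, so it is null-homotopic. As $X\to L$ has
degree one, $\Gamma\times_LX$ is framed cobordant to $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Sym}]
The class in Lemma \ref{Lem:Boundary} is zero. By Lemma \ref{Lem:Kappa},
$\kappa_-$ contributes a constant unit, which we cancel. We absorb $\kappa_+$
in the framing of $L$, keeping $[L]=\pm[K]$ by Lemma \ref{Lem:Frame}. Thus
$\int_LN_\tau(\xi)=0$. Taking fixed sets and orbit sets gives $\int_L\xi=0$ and
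$\int_L\Sym\xi=0$. Write $\xi=1+\xi_0$. By \eqref{Eq:Add},
$\Sym\xi=\xi+\Sym\xi_0$, so
\[
\int_L\xi_0=-[L],\qquad\int_L\Sym\xi_0=0 .
\]
By \eqref{Eq:Norm}, $\xi_0$ lifts to $\tilde\pi^0(L/\gamma)$. The space
$L/\gamma$ is $(n-2)$-connected. By Freudenthal's theorem, the stable
fundamental class of $L$ is represented in it by an actual map
$j\colon S^n\to L/\gamma$. On $\tilde\pi^0(L/\gamma)$ we then have
$\int_L=j^*$, which commutes with $\Sym$. Hence $\Sym[L]=0$.
\end{proof}

\subsection{Proof of the main result}
Let $\alpha\colon\pi_n^s\to KO_n$ be the unit map. It factors through spin
bordism, and for even $n>0$ it is zero unless $n\equiv2\bmod 8$.

\begin{Proposition}\label{Prop:Sym}
If $\Sym$ and $\alpha$ both vanish on a coset of the image of $J$ in $\pi^s_n$,
with $n\ge6$ even, then the coset contains $0$.
\end{Proposition}

\begin{Proposition}\label{Prop:Alpha}
$\alpha[K]=0$.
\end{Proposition}

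\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Theorem \ref{Thm:Sym} and the two propositions, some framing of the homotopy
sphere $K$ has $[K]=0$. So $K$ bounds a parallelizable manifold. Since $n$ is
even, it bounds a contractible one \cite[Theorem 5.1]{KM}, and the
$h$-cobordism theorem shows that $K$ is diffeomorphic to $S^n$.
\end{proof}

\section{The symmetric square on the cokernel of $J$}\label{Sec:Sym}

After inverting $2$, the orbit operation is the average of the underlying and
fixed operations. So $2\Sym y=y^2+y=y$ on $\pi_n^s[\frac12]$, and $\Sym$ is
injective there. In the rest of this section everything is completed at $2$.

\subsection{Background}
Let $Q_0S^0$ be the base component of the space representing $\pi^0$, and let
$\cJ$ be the fiber of $\psi^3-1\colon BO\to BSpin$. We use the following
results.
\begin{enumerate}
\item[(a)] The unit $Q_0S^0\to BO$ lifts to an additive map
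$e\colon Q_0S^0\to\cJ$. This map has a section, through which the $J$-map
$Spin\to Q_1S^0\simeq Q_0S^0$ factors. Thus $Q_0S^0\simeq\cJ\times C$, where
$C$ is the fiber of $e$. This is Sullivan's splitting; see
\cite[Chapters V and VIII]{Ma}.
\item[(b)] $C$ has trivial $K$-theory \cite{HS}, so every map $C\to\cJ$ is
null-homotopic.
\item[(c)] For $n\ge6$, the group $\pi_n\cJ$ vanishes if $n\equiv4,6$, is
covered by the image of $J$ if $n\equiv0$, and injects into $\pi_nBO$ if
$n\equiv2\bmod8$ \cite{Ad}.
\item[(d)] For a finite $2$-group $P$, the ring $\pi^0(BP)$ is the $2$-adic
completion of the Burnside ring of finite $P$-sets \cite{Ca}. Likewise
$K^0(BP)$ is the $2$-adic completion of the representation ring \cite{At}. The
$2$-adic topologies agree with those given by the skeleta of $BP$.
\end{enumerate}
An element of the completed Burnside ring is determined by its \emph{marks}
$\phi_H$, $H\subset P$, which count the points fixed by $H$.

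\subsection{Iterating the operation}
Put $\theta=\Sym-\operatorname{id}$. It sends a set to its set of two-element
subsets. An $H$-invariant two-element subset is either a pair of fixed points
or an orbit $H/H'$ with $[H:H']=2$. There are $2^r-1$ such subgroups $H'$,
where $(\Z/2)^r$ is the Frattini quotient of $H$. Hence
\begin{equation}\label{Eq:Marks}
\phi_H(\theta x)=\phi_H(x)\Bigl(\tfrac12\phi_H(x)-2^{r-1}\Bigr)
+\tfrac12\sum_{H'}\phi_{H'}(x).
\end{equation}
By continuity this holds for all $x\in\pi^0(BP)$.

\begin{Lemma}\label{Lem:Burnside}
Let $x\in\tilde\pi^0(BP)$ satisfy $e(\theta^jx)=0$ for all $j\ge0$. Then
$\theta^jx\to0$.
\end{Lemma}

\begin{proof}
We show that $t_j=\phi_H(\theta^jx)\to0$ in the $2$-adic integers, by induction
on $|H|$. If $H$ is cyclic, $t_j$ is a character value of the image of
$\theta^jx$ in $K^0(BP)$, so it is zero. Otherwise $r\ge2$, and by induction
the sum in \eqref{Eq:Marks} tends to zero. It is enough to show that $4$
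divides $t_j$ for all large $j$, because the factor $\frac12t_j-2^{r-1}$ is
then even.

Suppose not. By compactness, the restrictions of the $\theta^jx$ to $BH$ have a
limit point whose mark at $H$ is not divisible by $4$ and whose other marks
vanish. It lies in the closed subgroup $\ker e$. So does the $2$-adic multiple
$x'$ of it which has $\phi_H(x')=-2$.

Let $E$ be the real regular representation of the Frattini quotient of $H$. Its
$H$-fixed subspace is a line, and the fixed subspace of any proper subgroup has
even dimension. Comparing marks shows that $1+x'$ is the $J$-image of the
automorphism $-1$ of $E$. As $r\ge2$, the representation $E$ is orientable and
of even dimension, so this automorphism lifts to a map $BH\to Spin$. By (a),
$x'$ factors through the section of $e$. Since $e(x')=0$ we get $x'=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Sym}]
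By (c), the coset contains an element $y$ with $e(y)=0$. Regard the projection
$Q_0S^0\to C\to Q_0S^0$ as a class $\varrho\in\tilde\pi^0(Q_0S^0)$. Then
$y^*\varrho=y$, and $e(\theta^j\varrho)=0$ for all $j$ by (b).

For large $N$ the map $B\Sigma_N\to Q_0S^0$ is a homology isomorphism through
degree $n+1$. So $y\colon S^n\to Q_0S^0$ factors stably through a finite
skeleton of $B\Sigma_N$. By Lemma \ref{Lem:Burnside}, $\theta^j\varrho$ tends
to zero on the classifying space of a Sylow $2$-subgroup of $\Sigma_N$. By the
transfer it also tends to zero on $B\Sigma_N$. Hence
$\theta^jy=y^*(\theta^j\varrho)=0$ for large $j$. But $\Sym y=0$ means
$\theta y=-y$, so $y=0$.
\end{proof}

\section{Folds and the $\alpha$-invariant}\label{Sec:Alpha}

This section is needed only for $n\equiv2\bmod8$. We return to the Lagrangian
$L$ of Section \ref{Sec:Top} and put $\pi=\re\colon L\to\R^n$.

\subsection{Reduction to folds}
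We use the relative form of \cite[Theorem 1.11]{AG1}. Suppose that the Gauss
map of $L$ can be deformed, relative to a neighborhood of a closed set $A$, so
as to become transverse to $i\R^n$ outside $A$. Then, after a Hamiltonian
isotopy fixed near $A$, all singularities of $\pi$ outside $A$ are folds.

\begin{Lemma}\label{Lem:Folds}
After a Hamiltonian isotopy of $L$, all singularities of $\pi$ are folds.
\end{Lemma}

\begin{proof}
Rotate $L$ so that its handle is $\{\zeta(t)v\}$ with $\re\zeta>0$, and orient
$\zeta$ by $\beta$. By an area preserving isotopy, insert a small double spiral
in $\zeta$. It contains an arc along which $\arg\zeta'$ increases from $0$ to
$2\pi$ with positive derivative. On the corresponding piece
$A\cong S^{n-1}\times[0,1]$, the map $\pi$ has only folds. There $TL=M\R^n$,
where $M$ multiplies $\C v$ by $\zeta'$ and its orthogonal complement by
$\zeta$. Extend $M$ over $L$ by deforming these two scalars linearly to $1$.
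Then $M\R^n$ is transverse to $i\R^n$ outside $A$.

Since $L$ retracts to $A$, we can change the frame $B$ by a map to $GL_n(\R)$
so that $B=M$ on $A$. The obstructions to a homotopy from $B$ to $M$ relative
to $A$ lie in $H^1(L,A;\pi_1U)$ and in $H^n(L,A;\pi_nU)=0$. The first vanishes
because both determinants have degree one on $\beta$. The quoted theorem now
applies, with $A$ slightly shrunk.
\end{proof}

The fold locus $\Sigma$ divides $L$ into closed regions $L^0$ and $L^1$, on
whose interiors $\pi$ preserves and reverses orientation respectively. For a
Euclidean line bundle $\ell$ on $L$ and $q\in\R^n$, put
\[
E^j_q=\bigoplus_{p\in\pi^{-1}(q)\cap(L^j\setminus\Sigma)}\ell_p,\qquad
E_q=E_q^0\oplus E_q^1 .
\]
For $q'$ near $q$ we have $E_{q'}=E_q\oplus F$, where $F$ is spanned by the
pairs of points born at the folds over $q$. Transport across $\Sigma$ gives an
isomorphism $\varphi\colon F^0\to F^1$. A \emph{matching} is a family of
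isomorphisms $d_q\colon E^0_q\to E^1_q$ such that, near each $q$, we have
$d_{q'}=d'_{q'}\oplus\varphi$ with $d'_{q'}\colon E_q^0\to E_q^1$ continuous in
$q'$.

\subsection{Floer operators of the fibers}

\begin{Lemma}\label{Lem:Matching}
Some line bundle $\ell$ admits a matching.
\end{Lemma}

\begin{proof}
For a regular value $q$, let $\pa_q$ be the Floer operator of $L$ and
$q+i\R^n$, for a generic $J$ near the standard structure. It is an odd operator
on $E_q$, where $\ell_p$ is the real orientation line of $p$. Its square is
$\pm m=\pm1$ \cite{Oh,FOOO}, so it is invertible. By monotonicity, a strip of
index $j$ from $p$ to $p'$ has area $\mathfrak a(p)-\mathfrak a(p')+j/2$. Here
$\mathfrak a$, the action minus half the grading, extends continuously to each
of $L^0$ and $L^1$.

Fix any $q\in\R^n$ and consider regular values $q'$ near it. Give each
generator the limiting value of $\mathfrak a$ as $q'\to q$. The \emph{weight}
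of a matrix entry from $p$ to $p'$ is $\mathfrak a(p)-\mathfrak a(p')$, plus
$\frac12$ if the entry is odd. Call an even map \emph{unipotent} if it is the
identity plus entries of positive weight.

Only finitely many weights occur. So, close enough to $q$, the operators
$\pa_{q'}$ and the continuation maps intertwining them have no entries of
negative weight. Entries of weight zero count strips of small energy. These
stay near one point of $\pi^{-1}(q)$, so they are the entries of local Floer
theory \cite{Fl}. Thus in weight zero the continuation maps are the identity on
$E_q$ and do not mix it with $F$. The local Floer homology of a fold point
vanishes over $\Z$, since that intersection can be removed. So the weight zero
part of $\pa_{q'}$ is $x_i\mapsto\pm y_i$ on the newborn pairs $(x_i,y_i)$, and
zero otherwise. By local continuation the signs are locally constant along
$\Sigma$.

The matrix $y_j^*(\pa x_i)$ is triangular with diagonal entries $\pm1$. It
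follows that the span of the $x_i$ and $\pa x_i$, and the common kernel of the
$y_i^*$ and $y_i^*\pa$, are complementary $\pa$-invariant subspaces. Replace
$y_i$ by $\pm\pa x_i$, and correct the generators of $E_q$ by multiples of the
$x_i$ so that they lie in the common kernel. This change of basis is unipotent.
It splits $\pa_{q'}$ into an operator $\delta$ on $E_q$ and blocks
$x_i\mapsto\pm y_i\mapsto\pm x_i$. We extend $\ell$ over $\Sigma$ by declaring
the component $F^0\to F^1$ of these blocks to be $\varphi$.

Given two such splittings, at the same or at different $q'$, compress a
continuation map to $E_q$. The result is unipotent and intertwines the two
operators $\delta$. So the orbit $\cO_q\subset\operatorname{Iso}(E^0_q,E^1_q)$
of $\delta|_{E^0_q}$ under the unipotent group of $E_q$ depends only on $q$. It
is contractible, because the group and the stabilizer are both affine spaces.
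Positive weights stay positive near $q$, and the pairs can be split off in two
stages. Hence
\begin{equation}\label{Eq:Nest}
\cO_q\oplus\varphi\subset\cO_{q'}
\qquad\text{for all $q'$ near $q$, regular or not.}
\end{equation}

Cover $\pi(L)$ by finitely many balls, with centers $q_i$, such that
\eqref{Eq:Nest} holds for $q_i$ on the ball of three times the radius. Order
them by decreasing radius. If the balls $i_0<\dots<i_l$ contain $q$, then
\eqref{Eq:Nest} gives compatible inclusions
$\cO_{q_{i_0}}\subset\dots\subset\cO_{q_{i_l}}\subset\cO_q$. By induction on
dimension, map each simplex of the nerve into the contractible orbit of its
last vertex, compatibly with its faces. Composing with a partition of unity
gives a matching.
\end{proof}

\subsection{The index of a fold map}

\begin{proof}[Proof of Proposition \ref{Prop:Alpha}]
Choose $\psi\colon L\to\R$ which cuts out $\Sigma$ transversally and is
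negative on the interior of $L^0$. Then $(\pi,\psi)\colon L\to\R^{n+1}$ is an
immersion, and it gives $L$ a spin structure. The direct image
$\pi_!\ell\in KO^0_c(\R^n)=KO_n$ is the $\alpha$-invariant of $L$ for this spin
structure twisted by $\ell$. Both spin structures of $L$ extend over the trace
of the surgery, so $\pi_!\ell=\pm\alpha[K]$. We show that a matching forces
$\pi_!\ell=0$.

Represent $KO^1$ by $U/O$, the space of symmetric unitary matrices. The Thom
class of an interval is then $t\mapsto e^{2\pi it}$, $0\le t\le1$. Thicken the
immersion to a local diffeomorphism $L\times(0,1)\to\R^{n+1}$. The class
$\pi_!\ell\in KO^1_c(\R^{n+1})$ is the direct sum, over the preimages $(p,t)$
of a point, of $e^{2\pi it}$ acting on $\ell_p\otimes\C$.

Regard this as a family of loops parametrized by $q\in\R^n$. As the last
coordinate increases, one crosses the sheets of $L^0$, and then those of $L^1$
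in the opposite direction. Near a fold the two crossings merge and are only
partial, as in the model $t=x_1-x_{n+1}^2$. After synchronizing the crossings,
the loop is
\[
\exp(2\pi it\,S^0_q),\quad0\le t\le1,\qquad\text{followed by}\qquad
\exp\bigl(2\pi i(1-t)S^1_q\bigr),\quad0\le t\le1 .
\]
Here $S_q^j$ multiplies $\ell_p\subset E_q^j$ by $\rho(p)$, where
$\rho\colon L\to[0,1]$ vanishes on $\Sigma$, is symmetric across the fold, and
equals $1$ outside a thin collar of $\Sigma$. Each of $E^0_q$ and $E_q^1$ is
embedded isometrically in a fixed Euclidean space, continuously on every sheet,
and the two embeddings agree under $\varphi$ on the collar. The homotopy class
does not depend on these embeddings, since two choices placed in orthogonal
spaces are joined by a rotation.

Take a matching $d$ from Lemma \ref{Lem:Matching} and make it orthogonal by
polar decomposition. By compactness of $\Sigma$ we may take the collar so thin
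that $d$ agrees with $\varphi$ on it. Embed $E^0_q$ by composing $d_q$ with the
embedding of $E^1_q$. Then $S^0_q=S^1_q$, so each loop is a path followed by
its reverse. Hence $\pi_!\ell=0$.
\end{proof}

\end{document}
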